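# Exponential bounds for irredundant covers of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** If an abelian or nilpotent group is irredundantly covered by $k$ cosets, then the intersection of the corresponding subgroups has index at most $k^k/k!\le e^{k-1}$. If an arbitrary group is irredundantly covered by $k$ subgroups, then their intersection has index at most $C^k$ for an absolute constant $C$. We also prove the Alon–Jaeger–Tarsi conjecture for every prime $p\ge 11$.

## 1. Introduction

A cover is *irredundant* if none of its members can be omitted. Consider an irredundant cover
$$G=x_1H_1\cup\dots\cup x_kH_k,\qquad\text{and put}\qquad N=|G:H_1\cap\dots\cap H_k|.$$
Neumann [Ne] proved that $N$ is finite. Factoring out the core of $\bigcap H_i$, we may assume that $G$ is finite.

### Previous results

*Abelian groups.* Szegedy [Sz, Theorem 4] proved that if $G$ is abelian and $N=\prod p^{\alpha_p}$, then
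$$k\ge 1+\sum_p\alpha_p. \tag{1}$$
Extending a conjecture of Pyber, he conjectured that $N\le C^k$. Nagy, Pach and Tomon proved $N\le e^{O(k\log\log k)}$ in [NPT1]. Their preprint [NPT2] gives $N\le 20^k$.

*Arbitrary groups.* Tomkinson [To] proved $N\le k!$, which is sharp for cosets. For covers by subgroups an exponential bound is conjectured; see [Sz, §1] and [NPT2, §1]. The best upper bound recorded in [NPT2] improves $k!$ only by a polynomial factor. Sambale [Sa] recently bounded each individual index $|G:H_i|$ by $2^{k-1}$.

*Nowhere-zero vectors.* The Alon–Jaeger–Tarsi conjecture says that for $q\ge4$ and $M\in \mathrm{GL}_n(\mathbb F_q)$ there is an $x$ such that neither $x$ nor $Mx$ has a zero coordinate. Alon and Tarsi [AT] proved it for nonprime $q$. Nagy and Pach [NP] proved it for primes $p>61$, $p\ne79$. The preprint [NPT2] adds $p=79$, and for large $p$ it allows $p^\alpha$ forbidden values in each coordinate, for any $\alpha<1/4$.

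### New results

**Theorem 1.** *If $G$ is nilpotent, in particular if $G$ is abelian, then*
$$N\le \frac{k^k}{k!}\le e^{k-1}.$$
*Moreover, if $N=\prod p^{\alpha_p}$, then*
$$k\ge1+\alpha_2+\sum_{p\text{ odd}}\alpha_p\ln p. \tag{2}$$

**Theorem 2.**

1. *If $G$ is any group and the cover consists of subgroups, then $N\le 2^{60(k-1)}$.*
2. *If $G$ is solvable and the cover consists of arbitrary cosets, then $N\le(3e)^{k-1}$.*

**Theorem 3.** *Let $b_1,\dots,b_t$ be positive integers and let $p>e^tb_1\cdots b_t$ be prime. Let $M_1,\dots,M_t\in\mathrm{GL}_n(\mathbb F_p)$, and let $B_{ji}\subseteq\mathbb F_p$ satisfy $|B_{ji}|\le b_j$. Then some $x\in\mathbb F_p^n$ has $(M_jx)_i\notin B_{ji}$ for all $j$ and $i$.*

Theorem 1 strengthens (1) and lowers the base from $20$ to $e$. Theorem 2(1) proves the conjectured exponential bound for all groups. Theorem 3 with $t=2$ proves the Alon–Jaeger–Tarsi conjecture for every prime $p\ge11$, and allows any number of forbidden values below $\sqrt p/e$. None of the proofs relies on [NPT2].

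The base in Theorems 1 and 2 cannot be less than $9^{1/3}=2.08\ldots$, the growth rate of Tomkinson's examples. Indeed, give $\mathbb F_3^{2m}$ coordinates $u_j,v_j$. The $3m$ subgroups $\{u_j=cv_j\}$, $c\in\mathbb F_3$, together with $\{v_1=\dots=v_m=0\}$, form an irredundant cover with $k=3m+1$ and $N=9^m$. We do not determine the optimal base, and we do not settle the Alon–Jaeger–Tarsi conjecture for $p=5,7$.

The main new step is in §2: an irredundant cover limits the order to which certain exponential sums can vanish. Section 3 reduces general covers to covers by maximal cosets. Sections 4 and 5 treat arbitrary groups. We write $[k]=\{1,\dots,k\}$, $\mathbb N=\{0,1,2,\dots\}$ and $\mathbf 1=(1,\dots,1)$.

## 2. Exponential sums

We use the following theorem.

**Theorem (Duistermaat and van der Kallen [DK]).** *Let $f$ be a complex Laurent polynomial in several variables. If $0$ lies in the convex hull of the exponents occurring in $f$, then $f^r$ has nonzero constant term for some $r\ge1$.*

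**Proposition 4.** *Let $A\le(\mathbb R/\mathbb Z)^k$ be a finite subgroup. Let $B_i\subset\mathbb R/\mathbb Z$ have finite size $b_i\ge1$. If the $k$ sets $\{a\in A:a_i\in B_i\}$ cover $A$ irredundantly, then*
$$|A|\le\frac{k^k}{k!}\,b_1\cdots b_k .$$

Let $\Gamma\le\mathbb R^k$ be the preimage of $A$, so that $|\Gamma:\mathbb Z^k|=|A|$. Let $\widetilde B_i\subset\mathbb R$ be the preimage of $B_i$. Throughout this section, $m$ is a positive integer divisible by every $b_i$. Put
$$\Omega_m=\Gamma\cap\prod_{i=1}^k[0,m/b_i),\qquad
\mathcal E_m=\operatorname{span}_{\mathbb C}\{\exp(x\cdot y):x\in\Omega_m\}.$$
The elements of $\mathcal E_m$ are entire functions of $y\in\mathbb C^k$. We call $x$ the *frequency* of $\exp(x\cdot y)$. Exponentials with distinct frequencies are linearly independent, so
$$\dim\mathcal E_m=\frac{|A|\,m^k}{b_1\cdots b_k}. \tag{3}$$
Since $\Gamma$ is a group, $s\in\mathcal E_m$ implies $s^r\in\mathcal E_{rm}$.

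For a nonzero weight vector $w\in\mathbb R_{\ge0}^k$, put $Y=\{i:w_i>0\}$ and $X=[k]\setminus Y$. Expand a nonzero entire function as
$$s=\sum_{a\in\mathbb N^Y}s_a(y_X)\,y_Y^a .$$
Let $\operatorname{in}_w s$ be the sum of the nonzero terms for which $w_Y\cdot a$ is least. This is a polynomial in $y_Y$ over the ring of entire functions of $y_X$. That ring is an integral domain, so $\operatorname{in}_w$ is multiplicative.

**Lemma 5.** *If $0\ne s\in\mathcal E_m$, then $\operatorname{in}_ws$ has no term $s_ay_Y^a$ with $a_i\ge m$ for all $i\in Y$.*

*Proof.* Suppose there is such a term. Since $X\ne[k]$ and the cover is irredundant, some $\gamma\in\Gamma$ has $\gamma_i\notin\widetilde B_i$ for all $i\in X$.

The function $s_a$ is a nonzero linear combination of the functions $\exp(x_X\cdot y_X)$ with $x\in\Omega_m$. Choose $x^0\in\Omega_m$ such that the frequency $x^0_X$ occurs in $s_a$. Put
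$$h=\gamma-x^0\in\Gamma,\qquad \tilde s=\exp(h\cdot y)\,s .$$
Then $\operatorname{in}_w\tilde s=\exp(h_X\cdot y_X)\operatorname{in}_ws$. So $a$ still has least weight in $\tilde s$, and the frequency $\gamma_X$ occurs in $\tilde s_a$.

The set $\widetilde B_i\cap[h_i,h_i+m/b_i)$ has exactly $m$ elements. Let $P_i$ be the monic polynomial of degree $m$ with these roots. Every frequency $x$ of $\tilde s$ lies in $\Gamma\cap\prod_i[h_i,h_i+m/b_i)$, so the covering property gives $\prod_iP_i(x_i)=0$. Therefore
$$\prod_{i=1}^kP_i(\partial/\partial y_i)\,\tilde s=0 .$$

Take the coefficient of $y_Y^{a-m\mathbf 1}$ in this identity. It involves only the functions $\tilde s_{a'}$ with $a-m\mathbf 1\le a'\le a$ coordinatewise. If $a'\ne a$, then $a'$ has smaller weight than $a$, so $\tilde s_{a'}=0$. Up to a nonzero factor, what remains is
$$\prod_{i\in X}P_i(\partial/\partial y_i)\,\tilde s_a=0 .$$
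This is impossible, because $\gamma_X$ occurs in $\tilde s_a$ and $\prod_{i\in X}P_i(\gamma_i)\ne0$. (If $X$ is empty, the last display reads $\tilde s_a=0$, which is also a contradiction.) ∎

**Lemma 6.** *Every nonzero $s\in\mathcal E_m$ vanishes at the origin to order less than $km$.*

*Proof.* Let $\Sigma\subseteq\mathbb N^k$ be the set of exponents in the Taylor series of $s$. Suppose that they all have total degree at least $km$. By Dickson's lemma $\Sigma$ has finitely many minimal elements, so
$$\mathcal P=\operatorname{conv}\Sigma+\mathbb R^k_{\ge0}$$
is a rational polyhedron. Let $t$ be least with $t\mathbf 1\in\mathcal P$. Then $t$ is rational and $t\ge m$.

The point $t\mathbf 1$ is on the boundary of $\mathcal P$. Choose $w\ne0$ with $w\cdot a\ge w\cdot t\mathbf 1$ for all $a\in\mathcal P$. Necessarily $w\in\mathbb R_{\ge0}^k$. Define $X$ and $Y$ from $w$ as above.

Write $t\mathbf 1=\sum_j\lambda_ja^j+u$, where $a^j\in\Sigma$, $\lambda_j>0$, $\sum\lambda_j=1$ and $u\in\mathbb R^k_{\ge0}$. Pairing with $w$ shows that every $a^j$ has least weight and that $u_Y=0$. Hence $t\mathbf 1_Y$ lies in the convex hull of the exponents of $F=\operatorname{in}_ws$.

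Specialize $y_X$ to a point at which none of the finitely many nonzero coefficients of $F$ vanishes. This gives $F_0\in\mathbb C[y_Y]$ with the same exponents as $F$. Choose an integer $d\ge1$ with $dt\in\mathbb Z$, and apply the Duistermaat–van der Kallen theorem to $F_0^d\,y_Y^{-dt\mathbf 1}$. We obtain a positive multiple $r$ of $d$ such that $y_Y^{rt\mathbf 1}$ occurs in $F_0^r$. It therefore occurs in $F^r=\operatorname{in}_w(s^r)$. Since $s^r\in\mathcal E_{rm}$ and $rt\ge rm$, this contradicts Lemma 5. ∎

*Proof of Proposition 4.* By Lemma 6, an element of $\mathcal E_m$ is determined by its Taylor coefficients of degree less than $km$. By (3),
$$\frac{|A|\,m^k}{b_1\cdots b_k}\le\binom{km+k-1}{k}.$$
Divide by $m^k$ and let $m\to\infty$. ∎

Comparing a dimension with an order of vanishing is a standard device. Its use here was suggested by Fujita-type criteria for base points on abelian varieties, as studied by A. Ito and Z. Jiang.

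*Proof of Theorem 3.* Suppose that the sets $\{x:(M_jx)_i\in B_{ji}\}$ cover $\mathbb F_p^n$. Take an irredundant subcover. Say it uses $k_j$ rows of $M_j$, and put $k=\sum k_j$. These rows define a homomorphism
$$\mathbb F_p^n\to\mathbb F_p^k\cong(\tfrac1p\mathbb Z/\mathbb Z)^k .$$
Its image has order $p^r$ with $r\ge\max_jk_j\ge1$. Proposition 4 gives
$$p^r\le e^k\prod_jb_j^{k_j}\le(e^tb_1\cdots b_t)^r,$$
a contradiction. ∎

## 3. Reduction to maximal cosets

The following lemma adapts the iteration in [Sz, §3] and the reduction to hyperplanes in [NPT1, §4].

A *block* of a finite group $G$ is a left coset $gM$ of a subnormal subgroup $M$. Suppose that for each block $gM$, certain left cosets contained in it are declared *admissible*. We require:

**(R)** If $C$ is admissible in $gM$, and $xD\subseteq gM$ is a block meeting $C$, then $C\cap xD$ is admissible in $xD$.

Let $\nu\ge1$ be a completely multiplicative function on the positive integers. Let $\beta$ be a nondecreasing function on the positive integers with
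$$\beta(1)=1,\qquad\beta(r)\beta(s)\le\beta(r+s-1).$$

Consider an irredundant cover of a block $gM$ by admissible sets $C_1,\dots,C_k$, where $C_i$ is a left coset of $J_i\le M$. Call a nonempty set $X\subseteq[k]$ *$t$-good* if some subnormal subgroup $D\le\bigcap_{i\in X}J_i$ of $M$ satisfies $\nu(|M:D|)\le\beta(t)$. Call the cover *maximal* if $k\ge2$ and each $C_i$ is maximal among the proper admissible subsets of $gM$.

**Lemma 7.** *Suppose that every maximal cover of a block has an $|X|$-good set $X$. Then for every irredundant cover of a block by $k$ admissible sets, $[k]$ is $k$-good.*

*Proof.* Use induction on $k$, and for fixed $k$ use downward induction on $\sum|C_i|$. If $k=1$, take $D=M$. Let $k\ge2$.

We first find a set $X$ that is $\min(|X|+1,k)$-good. If the cover is maximal, the hypothesis provides one. Otherwise we may assume that $C_k\subsetneq C_k'\subsetneq gM$ with $C_k'$ admissible. An irredundant subcover of $C_1,\dots,C_{k-1},C_k'$ consists of $C_k'$ and the $C_i$ with $i$ in some nonempty $X\subseteq[k-1]$. The induction hypothesis applies to this subcover and shows that $X$ is $(|X|+1)$-good.

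Now suppose that $X\ne[k]$ is $(|X|+1)$-good, with witness $D$. By irredundancy, some $x\in gM$ lies in no $C_i$ with $i\in X$. The whole block $xD$ then avoids these $C_i$. So it is irredundantly covered by the sets $C_i\cap xD$, $i\in Y$, for some nonempty $Y\subseteq[k]\setminus X$.

Since $|Y|<k$, induction gives a subnormal subgroup $D_1\le D\cap\bigcap_{i\in Y}J_i$ with $\nu(|D:D_1|)\le\beta(|Y|)$. Hence
$$\nu(|M:D_1|)\le\beta(|X|+1)\,\beta(|Y|)\le\beta(|X\cup Y|).$$
Thus $X\cup Y$ is $|X\cup Y|$-good. Repeating this step, we reach $[k]$. ∎

*Proof of Theorem 1.* Declare all cosets contained in a block admissible. In a maximal cover of $gM$, each $J_i$ is a maximal subgroup of the nilpotent group $M$. So $J_i$ has prime index and is the kernel of a homomorphism $\chi_i:M\to\mathbb R/\mathbb Z$. Put $D=\bigcap J_i$. Translate the cover to $M$, and apply Proposition 4 to the image of $(\chi_1,\dots,\chi_k)$ with all $b_i=1$. This gives $|M:D|\le k^k/k!$.

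Put $\beta(k)=k^k/k!$. The ratios $\beta(k+1)/\beta(k)=(1+1/k)^k$ increase to $e$. Hence $\beta$ has the required properties, and $\beta(k)\le e^{k-1}$. Lemma 7 with $\nu(n)=n$, applied to the block $G$, proves the first assertion.

For (2), take $\beta(k)=e^{k-1}$, $\nu(2)=e$, and $\nu(p)=p$ for odd primes $p$. In a maximal cover, $M/D$ is a direct product of elementary abelian Sylow subgroups, and each coset imposes a condition on only one of them. If two or more primes occurred, irredundancy would let us avoid the conditions in each Sylow subgroup separately, leaving a point uncovered. So $M/D\cong\mathbb F_p^n$.

For odd $p$ we have already shown that $\nu(p^n)\le e^{k-1}$. For $p=2$ we have $n\le k-1$, because affine hyperplanes with independent normals do not cover the space. Lemma 7 now gives $\nu(N)\le e^{k-1}$, which is (2). ∎

## 4. Products of simple groups

We use the following standard facts about finite groups.

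**(G1)** [DH, Chapter A, §15] Let $H$ be maximal in $G$, with core $L$, and let $S/L$ be the socle of $G/L$. Then $G=SH$, and one of the following holds.

- $S/L$ is an abelian, self-centralizing minimal normal subgroup of $G/L$, and $H\cap S=L$. We then call $H$ *affine*.
- $S/L$ has trivial centralizer in $G/L$. It is either a nonabelian minimal normal subgroup, or the product of two such subgroups, each of which is the centralizer of the other.

**(G2)** (Wielandt; see [DH, Chapter A, §14] and [KS, §6.5].) A minimal normal subgroup normalizes every subnormal subgroup. If $T$ and $M$ are subnormal and $T$ is nonabelian simple, then $T\le M$ or $[T,M]=1$.

**(G3)** (Scott's lemma [Sc].) A subdirect product of nonabelian simple groups is a direct product of full diagonal subgroups, one for each class of a partition of the factors.

**(G4)** (Praeger and Saxl [PS].) A primitive permutation group of degree $d$ that does not contain $\operatorname{Alt}(d)$ has order at most $4^d$.

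**(G5)** Every nonabelian finite simple group $T$ is 2-generated [AG], so $|\operatorname{Aut}T|\le|T|^2$. This is our only use of the classification of finite simple groups.

For a nonabelian simple group $T$, put $u(T)=\max(5,\log_4|T|)$. Note that $u(T)\le|T|^{1/2}$. Every proper subgroup $R<T$ satisfies
$$|T:R|\ge u(T),\quad\text{unless }T=\operatorname{Alt}(d),\ d\ge10,\text{ and }R\text{ is a point stabilizer}. \tag{4}$$
To see this, let $d\ge5$ be the index of a maximal subgroup containing $R$, and apply (G4) to the action on its cosets. Since $d!/2\le4^d$ for $d\le9$, only the case $T=\operatorname{Alt}(d)$, $d\ge10$, $R\le\operatorname{Alt}(d-1)$ remains. If this inclusion is proper, then $|T:R|\ge d(d-1)\ge u(T)$.

The exception in (4) is what allows factorial growth for coset covers. For subgroup covers, one derangement avoids all the point stabilizers at once.

**Lemma 8.** *Let $S\trianglelefteq G$ be a direct product of nonabelian simple groups, called its factors. Let $M$ be subnormal in $G$, and let $E$ be the product of the factors contained in $M$. Let $H_i$, $i\in Z$, be maximal subgroups of $G$ whose cores $L_i$ satisfy $L_i\le S$ and $S/L_i=\operatorname{Soc}(G/L_i)$. If the $H_i$ cover a coset $xE$, then some nonempty $X\subseteq Z$ satisfies*
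$$\Bigl|M:M\cap\bigcap_{i\in X}L_i\Bigr|\le2^{60(|X|-1)}.$$

*Proof.* Suppose that there is no such $X$. We construct $z\in E$ such that $xz$ lies in no $H_i$.

**Step 1: assigning subgroups to coordinates.** By (G2), $M$ centralizes the factors outside $E$. Group the factors of $E$ into $M$-orbits, and write
$$E=E_1\times\dots\times E_m,\qquad E_j\cong T_j^{r_j},\qquad z=(z_1,\dots,z_m).$$
Put $q_j=u(T_j)^{r_j}$ and $n_j=\lceil q_j/12\rceil$. By (G5),
$$|\operatorname{Aut}E_j|\le|T_j|^{2r_j}\,r_j!\le16^{r_ju(T_j)}\,2^{r_j^2}\le32^{q_j}\le2^{60n_j}.$$

Each $L_i$ is a product of factors, and each $E_j$ either lies in $L_i$ or meets it trivially. Put $\mathcal N(i)=\{j:E_j\not\le L_i\}$ and $\mathcal N(X)=\bigcup_{i\in X}\mathcal N(i)$. An element of $M$ that centralizes $E_j$ for all $j\in\mathcal N(i)$ centralizes $S/L_i$, so it lies in $L_i$ by (G1). Hence
$$\Bigl|M:M\cap\bigcap_{i\in X}L_i\Bigr|\le\prod_{j\in\mathcal N(X)}2^{60n_j}.$$
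Our supposition now gives $\sum_{j\in\mathcal N(X)}n_j\ge|X|$ for every $X$. By Hall's theorem we can choose $j(i)\in\mathcal N(i)$ for each $i\in Z$, with each $j$ chosen at most $n_j$ times.

**Step 2: conditions that avoid one subgroup.** Fix $i$. For each factor $T\not\le L_i$, let $R_T$ be the projection of $H_i\cap S$ to $T$.

If $S/L_i$ is a product of two minimal normal subgroups, then $H_i/L_i$ supplements each of them, so $R_T=T$ for all these $T$. Otherwise $H_i$ permutes these factors transitively, and the $R_T$ are conjugate. So either every $R_T$ is proper, or $R_T=T$ for every $T\not\le L_i$. Call $i$ *exceptional* if the $R_T$ are point stabilizers in $\operatorname{Alt}(d)$ with $d\ge10$.

Let $i$ be nonexceptional and put $j=j(i)$. We claim that $xz\notin H_i$ can be guaranteed by one condition of one of these two kinds:

- **(a)** a condition on $z_j$ that excludes at most a proportion $1/q_j$ of its values;
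- **(b)** a condition on a pair $(z_j,z_{j'})$, $j'\ne j$, that for each value of either coordinate excludes at most one value of the other.

The set $\{z\in E:xz\in H_i\}$ is empty or a left coset of $H_i\cap E$. It is therefore enough to examine the projections of $H_i\cap E$. If the $R_T$ are proper, its projection to $E_j$ has index at least $q_j$ by (4). This gives (a).

Suppose instead that $R_T=T$ throughout. By (G3), the factors outside $L_i$ fall into classes such that $(H_i\cap S)/L_i$ is a product of full diagonal subgroups of these classes. The partition is invariant under $G=SH_i$. No class is a singleton $\{T\}$, since otherwise $H_i$ would contain the normal closure of $T$, forcing $T\le L_i$.

Choose a factor $T\le E_j$ and another factor $T_0$ in its class. Conjugating the pair $(T,T_0)$ by $M$ gives the following alternatives.

- If $T_0\not\le E$, every class meeting $E_j$ contains a factor outside $E$. Then $H_i\cap E$ projects trivially to $E_j$, which gives (a).
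- If $T_0\le E_j$, every class meeting $E_j$ contains at least two of its factors. The projection to $E_j$ has index at least $|E_j|^{1/2}\ge q_j$, which gives (a).
- If $T_0\le E_{j'}$ with $j'\ne j$, a class meets $E_j$ exactly when it meets $E_{j'}$. The projection to $E_j\times E_{j'}$ then meets both $E_j$ and $E_{j'}$ trivially, which gives (b).

This proves the claim.

**Step 3: ordering the coordinates.** Let $\emptyset\ne Y\subseteq[m]$. At most $\sum_{j\in Y}n_j$ of the conditions involve only coordinates in $Y$, and each involves at most two coordinates. So some $j\in Y$ occurs in at most $2n_j$ of them.

Remove such coordinates one at a time, and then reverse the order. We may thus assume that for every $j$, at most $2n_j$ conditions have $z_j$ as their last coordinate. Once $z_1,\dots,z_{j-1}$ are chosen, these conditions exclude at most a proportion $2n_j/q_j$ of the values of $z_j$. From the definition of $n_j$,
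$$2n_j/q_j\le2/5\ \text{ always},\qquad 2n_j/q_j<1/3\ \text{ if }q_j\ge10. \tag{5}$$

**Step 4: the exceptional subgroups.** Let $\mathcal O$ be a $G$-orbit of factors isomorphic to $\operatorname{Alt}(d)$, $d\ge10$, that contains a factor of $E$. Let $j$ be the last index for which the factors of $E_j$ lie in $\mathcal O$. Then $q_j\ge\log_4(10!/2)>10$.

Choose a factor $T\le E_j$, and let $\ell$ be the length of its orbit under $\langle x\rangle$. The element
$$(xz)^\ell=x^\ell z^{x^{\ell-1}}\cdots z^xz$$
induces an automorphism $\rho(z)\in\operatorname{Aut}T=\operatorname{Sym}(d)$. We impose the further condition that $\rho(z)$ has no fixed point in $[d]$.

This condition avoids every exceptional $H_i$ for which $\mathcal O$ is the set of factors outside $L_i$. Indeed, if $xz\in H_i$, then $(xz)^\ell$ normalizes both $T$ and $H_i\cap S$. It therefore normalizes the point stabilizer $R_T$, so $\rho(z)$ fixes a point. Every exceptional $i$ is handled by some such $\mathcal O$, because $\mathcal N(i)\ne\emptyset$.

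The permutation $\rho(z)$ depends only on the components of $z$ in the $\langle x\rangle$-orbit of $T$, hence only on $z_1,\dots,z_j$. When the $T$-component of $z$ varies and the others are fixed, $\rho(z)$ runs once through a coset of $\operatorname{Alt}(d)$.

There are at least $d!/e-1$ derangements in $\operatorname{Sym}(d)$, and the numbers of even and odd ones differ by $d-1$. So derangements form a proportion at least $1/e-d/d!>1/3$ of either coset. The new condition therefore excludes less than $2/3$ of the values of $z_j$.

Each $j$ receives at most one condition in Step 4. By (5), we can choose $z_1,\dots,z_m$ in turn so that all conditions hold. Then $xz$ is uncovered, a contradiction. ∎

## 5. Proof of Theorem 2

### 5.1 Admissible cosets

Call a subgroup $J\le M$ *full in $M$* if $(J\cap U)W=U$ whenever $U$ is subnormal in $M$, $W\trianglelefteq U$, and $U/W$ is nonabelian simple. Every overgroup of a full subgroup is full. If $J$ is full in $M$ and $D$ is subnormal in $M$, then $J\cap D$ is full in $D$.

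**Lemma 9.** *A maximal subgroup $H$ of a finite group $G$ is full if and only if it is affine.*

*Proof.* Let $L$ and $S$ be as in (G1). If $H$ is not affine, choose a simple factor $U/L$ of $S/L$ not contained in $H/L$. Then $(H\cap U)L\ne U$, so $H$ is not full.

Let $H$ be affine, and let $U,W$ be as in the definition. Replace $U$ by the last term of its derived series, and $W$ by its intersection with that term. We may thus assume that $U$ is perfect. Use bars for images modulo $L$, and put $V=\bar S$.

By (G2), $\bar U$ is normal in $V\bar U$, and the quotient is abelian. The subgroup $Q=\bar H\cap V\bar U$ complements $V$ in $V\bar U$. It is isomorphic to a quotient of $\bar U$, so it is perfect. Hence $Q\le\bar U$, and therefore
$$U=(U\cap S)(U\cap H).$$
The image of $U\cap S$ in $U/W$ is trivial or everything. In the first case $U\cap H$ maps onto $U/W$. In the second case its subgroup $(U\cap S)'\le U\cap L$ already does. ∎

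Declare a nonempty subset of a block $gM$ admissible if it is either

- a left coset of a full subgroup of $M$, or
- of the form $gM\cap H$ with $H\le G$.

Property (R) holds. Every subgroup is admissible in the block $G$. If $G$ is solvable, every coset is admissible.

We apply Lemma 7 with $\nu(n)=n$ and $\beta(k)=c^{k-1}$, where $c=2^{60}$ in general and $c=3e$ for solvable $G$. It suffices to prove the following.

**Proposition 10.** *For every maximal cover $C_1,\dots,C_k$ of a block $gM$, there are a nonempty $X\subseteq[k]$ and a subgroup $D\trianglelefteq M$ with $D\le\bigcap_{i\in X}J_i$ and $|M:D|\le c^{|X|-1}$.*

### 5.2 Proof of Proposition 10

The proof isolates one family of related chief factors, in the spirit of Gaschütz's theory of crowns. For $K\trianglelefteq P$, say that a chief factor of $P$ *occurs in* $P/K$ if it is $P$-isomorphic to a chief factor of $P/K$. We need the following observation.

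**(JH)** *Let $R\le I$ and $K_1,\dots,K_s$ be normal subgroups of $P$, and put $R^*=\bigcap K_j$. If no chief factor between $R$ and $I$ occurs in any $P/K_j$, then $I=(I\cap R^*)R$.*

Indeed, a chief factor between $(I\cap R^*)R$ and $I$ would occur in $P/R^*$. By the Jordan–Hölder theorem it would then occur in some $P/K_j$. Here and below, an empty intersection is the whole group.

Replace $G$ by $\langle g,M\rangle$. Suppose that $C_i=gM\cap H$ with $H\le G$. Since $gM$ generates $G$, the maximality of $C_i$ lets us take $H$ maximal in $G$. If $H$ is affine, then $H\cap M$ is full in $M$ by Lemma 9. Whenever $J_i$ is full in $M$, it is maximal in $M$ by the maximality of $C_i$, and hence affine. We can therefore partition $[k]=Z_1\sqcup Z_2$ as follows.

- For $i\in Z_1$, $J_i$ is an affine maximal subgroup of $M$. Let $K_i$ be its core in $M$, and put $V_i=I_i/K_i=\operatorname{Soc}(M/K_i)$. Then $I_i=C_M(V_i)$ and $J_i\cap I_i=K_i$.
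- For $i\in Z_2$, $C_i=gM\cap H_i$ with $H_i$ a nonaffine maximal subgroup of $G$. Let $L_i$ be its core in $G$, and put $S_i/L_i=\operatorname{Soc}(G/L_i)$ and $K_i=M\cap L_i$.

In both cases $K_i\trianglelefteq M$ and $C_iK_i=C_i$. Put $L=\bigcap_{i\in Z_2}L_i$ and $K=M\cap L$.

**Case A: some $V_i$ does not occur in $M/K$.** Among these $V_i$, choose $V$ whose centralizer $I=C_M(V)$ is minimal under inclusion. Put
$$Z=\{i\in Z_1:V_i\cong_MV\},\qquad R=\bigcap_{i\in Z}K_i,\qquad R^*=\bigcap_{j\notin Z}K_j .$$
Then $I_i=I$ for $i\in Z$. So $I/R$ is abelian, and all chief factors of $M$ between $R$ and $I$ are $M$-isomorphic to $V$.

We claim that $V$ does not occur in $M/K_j$ for any $j\notin Z$. For $j\in Z_2$ this holds because $K\le K_j$. Suppose it fails for some $j\in Z_1\setminus Z$. Then $V$ is $M$-isomorphic to an abelian chief factor $U/W$ with $W\ge I_j$, so $I\ge U>I_j$. By the minimality of $I$, the module $V_j$ occurs in $M/K$. Hence $K\le C_M(V_j)=I_j$. But then $V$ occurs in $M/K$, a contradiction.

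By (JH), $I=(I\cap R^*)R$. By irredundancy, some $x\in gM$ lies in no $C_j$ with $j\notin Z$. The coset $x(I\cap R^*)$ avoids all these $C_j$, so it is covered by the $C_i$ with $i\in Z$. These are unions of cosets of $R$, so they cover $xI$.

Choose a minimal $X\subseteq Z$ whose sets cover $xI$, and put $D=\bigcap_{i\in X}K_i$. For $i\in X$, the set $C_i\cap xI$ is a coset of $K_i$. Theorem 1, applied to the abelian group $I/R$, gives $|I:D|\le e^{|X|-1}$.

Each of these $K_i$ has index $v=|V|$ in $I$, so $|X|\ge v$. Also $M/I$ embeds in $\operatorname{Aut}V$, so
$$|M:I|\le v^{\log_2v}\le3^{v-1}\le3^{|X|-1}.$$
Thus $|M:D|\le(3e)^{|X|-1}$. If $G$ is solvable, then $Z_2$ is empty and $K=M$, so Case A always applies.

**Case B: every $V_i$, $i\in Z_1$, occurs in $M/K$.** Then $Z_2$ is nonempty. Choose $S$ minimal under inclusion among the $S_i$, and put
$$Z=\{i\in Z_2:S_i=S\},\qquad R=\bigcap_{i\in Z}L_i,\qquad R^*=\bigcap_{j\in Z_2\setminus Z}L_j .$$
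Then $R\cap R^*=L$. By (G3), $S/R$ is a direct product of nonabelian simple groups.

For a chief factor $A$ of $G$, let $\mathcal I(A)$ be the group of elements of $G$ that induce inner automorphisms on $A$. By (G1), $\mathcal I(A)=S$ for every chief factor between $R$ and $S$. On the other hand, $\mathcal I(A)\ge S_j$ for every chief factor of $G/L_j$, because a minimal normal subgroup either centralizes or covers any given chief factor.

For $j\in Z_2\setminus Z$ we have $S_j\not\le S$. So (JH) gives $S=(S\cap R^*)R$. Consequently, the natural map
$$(S\cap R^*)/L\longrightarrow S/R$$
is an isomorphism.

By (G2), each simple factor of $(S\cap R^*)/L$ either lies in $ML/L$ or centralizes it. Let $F\le M$ be the preimage in $M$ of the product of the factors lying in $ML/L$. Then $F\trianglelefteq M$, and $F/K$ is a direct product of nonabelian simple groups. The image $E$ of $F$ in $G/R$ is exactly the product of the factors of $S/R$ contained in $MR/R$. Since $E$ is perfect, the derived subgroup $F'$ also maps onto $E$.

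We claim that $F'\le K_j$ for all $j\notin Z$. For $j\in Z_2\setminus Z$, this follows from $F\le M\cap R^*$. For $j\in Z_1$, the abelian chief factor $V_j$ occurs in $M/K$. Since $F/K$ has no abelian composition factor, $V_j$ occurs in $M/F$. Hence $F\le C_M(V_j)=I_j$, and so $F'\le K_j$.

By irredundancy, some $x\in gM$ lies in no $C_j$ with $j\notin Z$. By the claim, $xF'$ avoids all these $C_j$. So it is covered by the $H_i$ with $i\in Z$. Apply Lemma 8 in $G/R$ to the image of this coset. We obtain a nonempty $X\subseteq Z$ such that $D=M\cap\bigcap_{i\in X}L_i$ satisfies
$$|M:D|\le2^{60(|X|-1)}.$$
This subgroup is normal in $M$ and lies in $J_i=M\cap H_i$ for every $i\in X$. This proves Proposition 10, and with it Theorem 2. ∎
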